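\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\usepackage[centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\sh}{\mathsf h}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
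\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\End}{End}

\title[Algebraic approximation on Cantor sets]{Hausdorff dimension of points approximable by algebraic numbers on missing-digit Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $n\ge1$ and a missing-digit Cantor set $K$ of dimension $\delta>0$, and write $w_n$ and $w_n^*$ for the exponents of Mahler and Koksma. We show that, for all $w>n$ sufficiently close to $n$,
\[
\hdim\{x\in K:w_n(x)\ge w\}=\hdim\{x\in K:w_n^*(x)\ge w\}=\delta+\frac{n+1}{w+1}-1.
\]
This is a Baker--Schmidt theorem on $K$. For the middle-third Cantor set, it answers a question of Bugeaud and Durand near the critical exponent, in every degree. We also obtain the corresponding formula for simultaneous approximation to $x,x^2,\dots,x^n$. The main tool is an effective equidistribution theorem for the image of $K$ on the Veronese curve, proved by an entropy argument.
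\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $n\ge1$. The height $H(P)$ of an integer polynomial is the largest absolute value of its coefficients, and the height $H(\alpha)$ of an algebraic number is that of its minimal polynomial over $\Z$. For $x\in\R$, \emph{Mahler's exponent} $w_n(x)$ is the supremum of those $w$ for which
\[
0<|P(x)|\le H(P)^{-w}
\]
holds for infinitely many integer polynomials $P$ of degree at most $n$. \emph{Koksma's exponent} $w_n^*(x)$ is the supremum of those $w$ for which
\[
0<|x-\alpha|\le H(\alpha)^{-w-1}
\]
holds for infinitely many real algebraic numbers $\alpha$ of degree at most $n$. Finally, $\lambda_n(x)$ is the supremum of those $\lambda$ for which
\[
\max_{1\le i\le n}\dist(qx^i,\Z)\le q^{-\lambda}
\]
holds for infinitely many positive integers $q$. Every transcendental $x$ satisfies $w_n(x)\ge n$, $\lambda_n(x)\ge1/n$ and $w_n^*(x)\le w_n(x)$; see \cite{Bugeaud}.

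By Sprind\v zuk's theorem \cite{Sprindzuk}, Lebesgue almost every $x$ has $w_n(x)=w_n^*(x)=n$. The size of the exceptional sets was found by Baker and Schmidt \cite{BakerSchmidt} for $w_n^*$ and by Bernik \cite{Bernik} for $w_n$. For $w\ge n$,
\begin{equation}\label{eq:BS}
\hdim\{x:w_n^*(x)\ge w\}=\hdim\{x:w_n(x)\ge w\}=\frac{n+1}{w+1}.
\end{equation}
For $\lambda$ slightly larger than $1/n$, the work of Beresnevich \cite{Beresnevich} and of Beresnevich and Yang \cite{BY} gives $\hdim\{x:\lambda_n(x)\ge\lambda\}=\frac{n+1}{\lambda+1}-n+1$.

We study these sets inside a fractal. Given an integer $b\ge3$ and a set $\cD\subset\{0,\dots,b-1\}$ with at least two elements, the associated \emph{missing-digit set} and its dimension are
\[
K=\Big\{\sum_{i\ge1}x_ib^{-i}:x_i\in\cD\Big\},\qquad \delta=\frac{\log\#\cD}{\log b}.
\]
Let $\mu$ be the probability measure on $K$ under which the digits are independent and uniform. Kleinbock, Lindenstrauss and Weiss \cite{KLW} proved that Sprind\v zuk's theorem remains true for $\mu$.

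For Hausdorff dimension, most of the literature concerns $n=1$. On the middle-third Cantor set, Levesley, Salp and Velani \cite{LSV} showed that the points with $w_1(x)\ge w$ form a set of dimension at least $\delta/(w+1)$. Bugeaud and Durand \cite{BD} conjectured that, for small $w$, the codimension of this set is the sum of the codimensions of $K$ and of $\{w_1\ge w\}$. After partial results of Yu \cite{Yu} and Chen \cite{Chen}, He and Liao \cite{HL} confirmed this for $w$ close to $1$, using the equidistribution theory of B\'enard, He and Zhang \cite{BHZ1,BHZ2}.

Bugeaud and Durand also raised the question for approximation by algebraic numbers. In view of \eqref{eq:BS}, their heuristic predicts that
\begin{equation}\label{eq:prediction}
\hdim\{x\in K:w_n^*(x)\ge w\}=\delta+\frac{n+1}{w+1}-1
\end{equation}
as long as $w$ is not too large. Much less is known here when $n\ge2$. Kristensen \cite{Kristensen} gave upper bounds by a covering argument, and Zhang, Liu and Shi \cite{ZLS} gave an upper bound for generic translates of the middle-third Cantor set. The lower bound $\delta/(w+1)$ inherited from \cite{LSV} does not approach $\delta$ as $w\downarrow n$. For simultaneous approximation, there are constructions of points in missing-digit sets with a prescribed exponent $\lambda_n\ge1$; see \cite{Schleischitz}. To our knowledge, for the middle-third Cantor set the left side of \eqref{eq:prediction} was not known for any $n\ge2$ and any real $w>n$.

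We prove \eqref{eq:prediction} near the critical exponent, for all degrees and all missing-digit sets.

\begin{theorem}\label{t:main}
Let $n\ge1$, and let $K$ be a missing-digit set of dimension $\delta$. There is $\eps_0>0$ such that, for $n<w<n+\eps_0$ and
\[
s=\delta+\frac{n+1}{w+1}-1,
\]
we have $\cH^s(\{x\in K:w_n(x)=w_n^*(x)=w\})=\infty$ and
\[
\hdim\{x\in K:w_n(x)\ge w\}=\hdim\{x\in K:w_n^*(x)\ge w\}=s.
\]
\end{theorem}

\begin{theorem}\label{t:sim}
With $n$ and $K$ as above, there is $\eps_0>0$ such that, for $1/n<\lambda<1/n+\eps_0$ and
\[
s=\delta+\frac{n+1}{\lambda+1}-n,
\]
we have $\cH^s(\{x\in K:\lambda_n(x)=\lambda\})=\infty$ and $\hdim\{x\in K:\lambda_n(x)\ge\lambda\}=s$.
\end{theorem}

For $n=1$ both statements follow from \cite{HL}. Our $\eps_0$ is not explicit, and the problem for large exponents remains open.

\subsection{New ingredients}

Put $d=n+1$, and let $X$ be the space of unimodular lattices in $\R^d$, with its invariant probability measure $m_X$. For $T\ge1$ and $x\in\R$, let $\Lambda_T(x)\in X$ be the lattice of all vectors
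\[
\Big(T^{n/d}P(x),\ T^{-1/d}P'(x),\ \dots,\ T^{-1/d}\frac{P^{(n)}(x)}{n!}\Big),
\]
where $P$ runs over the integer polynomials of degree at most $n$. For a word $\omega$ over $\cD$, the \emph{branch} $K_\omega$ is the set of points of $K$ whose expansion begins with $\omega$, and $\mu_\omega$ is the normalized restriction of $\mu$ to it. Both theorems come from the following estimate, in which $\|\cdot\|_\Lip$ is the Lipschitz norm defined in Section~\ref{ss:lattices}.

\begin{theorem}\label{t:equi}
Let $\theta=\delta/(2d^3)$. There is $\kappa>0$ such that, for every integer $M\ge1$ and every $f:X\to\R$ with $\|f\|_\Lip<\infty$,
\[
\sum_{\omega\in\cD^{M-N}}\mu(K_\omega)\left|\int f(\Lambda_T(x))\,d\mu_\omega(x)-\int f\,dm_X\right|\ll T^{-\kappa}\|f\|_\Lip,
\]
where $T=b^M$ and $N=\lfloor\theta M\rfloor$.
\end{theorem}

Thus most branches of length about $T^{\theta-1}$ equidistribute. He and Liao \cite{HL} showed, for rational approximation, that control of most branches at such a scale suffices for a sharp lower bound. We use their argument in Section~\ref{s:proof}.

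The main work lies in Theorem~\ref{t:equi}. On a short branch the Veronese curve is almost a segment, so the associated random walk takes place in a copy of $\SL_2(\R)$ inside $\SL_d(\R)$. For $n\ge2$, such a walk can be trapped in the closed orbits of many intermediate subgroups. This does not happen for the measures in \cite{BHZ2,Shao,Zhang}, which spread in all directions at every scale. For Lebesgue measure on a curve, equidistribution without a rate is due to Shah \cite{Shah}, and Yang \cite{Yang} obtained effective results in $\SL_3(\R)$.

As in \cite{BH,BHZ1,BHZ2}, we show that the law of the walk has nearly full dimension and then apply mixing. We reach high dimension by Shannon's inequalities, without a projection theorem. There are three steps.
\begin{enumerate}
\item Seen from a reduced basis of the lattice, the unipotent direction of the walk does not concentrate near any proper subspace. This is a closing lemma in the spirit of \cite{EMV,LM}.
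\item At a suitable time and scale, the position of the walk carries almost no information about its latest steps. Its entropy along the unipotent direction is then nearly maximal. The underlying balance between entropy and dimension goes back to \cite{LY}.
\item At the same time and scale, the past and the future of the walk are almost independent, a finite form of the product structure in \cite{BPS}. One future is therefore compatible with many unipotent directions in general position, and their entropies add up. This is related to the high entropy method \cite{EK} and to the transversality argument in \cite{Tsujii}.
\end{enumerate}

\subsection{Notation}

Constants implied by $\ll$, $\asymp$ and $\mathrm O(\cdot)$ may depend on $n$, on $K$, and on parameters that have been fixed. The length of an interval $I$ is $|I|$. Vectors and matrices carry the Euclidean norm, and other linear maps carry the operator norm. The elementary matrices are $E_{ij}$, and $\Ad(g)Y=gYg^{-1}$.

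\subsection{Organization of the paper}

Section~\ref{s:prelim} collects the results that we quote. Section~\ref{s:walk} introduces the random walk and carries out step (1). Section~\ref{s:entropy} contains steps (2) and (3). Theorem~\ref{t:equi} is proved in Section~\ref{s:equi}, and Theorems~\ref{t:main} and~\ref{t:sim} in Section~\ref{s:proof}.

\section{Preliminaries}\label{s:prelim}

\subsection{Missing-digit sets}

The measure $\mu$ is Ahlfors regular:
\begin{equation}\label{eq:AR}
\mu(B(x,r))\asymp r^\delta\qquad(x\in K,\ 0<r\le1).
\end{equation}
We also need to know that sums of many points of $K$ are well spread.

\begin{lemma}\label{l:sums}
For every $\eps>0$ there is $r\ge1$ with the following property. Let $\ell\ge1$, and let $z_1,\dots,z_r$ be independent copies of $\sum_{i\le\ell}x_ib^{-i}$, with independent uniform digits $x_i\in\cD$. Then $z_1+\dots+z_r$ lies in a given interval $I$ of length at least $b^{-\ell}$ with probability $\mathrm O(|I|^{1-\eps})$.
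\end{lemma}

\begin{proof}
After an affine change of the digits, we may assume $0\in\cD$ and $\gcd\cD=1$. For large $r$, a sum of $r$ independent digits takes each value modulo $b$ with probability at most $b^{\eps-1}$. Compute $z_1+\dots+z_r$ from right to left. Whatever the carry, each digit of the result takes a given value with conditional probability at most $b^{\eps-1}$. This gives the bound for $b$-adic intervals, which suffices.
\end{proof}

\subsection{Hausdorff measure and content}

We write $\cH^s$ for Hausdorff measure and $\cH^s_\infty$ for Hausdorff content. If a measure $\nu$ satisfies $\nu(I)\ll|I|^s$ for all intervals $I$, then $\cH^s_\infty(E)\gg\nu(E)$ for all Borel sets $E$. To pass from content to measure, we use a mass transference principle of He.

\begin{theorem}[{\cite[Corollary 2.6]{He}}]\label{t:MTP}
Let $0<s<\delta$, and let $A_1,A_2,\dots$ be open subsets of $\R$. Suppose that there is $c>0$ such that
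\[
\limsup_{M\to\infty}\cH^s_\infty(K\cap A_M\cap B)\ge c\,\mu(B)
\]
for every ball $B$ of radius at most $1$ centered on $K$. Then $\cH^s(K\cap\limsup A_M)=\infty$.
\end{theorem}

\subsection{The space of lattices}\label{ss:lattices}

Let $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$, so that $X=G/\Gamma$. Let $\fg$ be the space of traceless real matrices, $\fg_\Z$ its integer points, and $D=d^2-1$ its dimension. Put $B_\rho=\{g\in G:\|g-1\|<\rho\}$ and
\[
\|f\|_\Lip=\sup|f|+\sup_{y\in X,\ g\ne1}\frac{|f(gy)-f(y)|}{\|g-1\|}.
\]
We write $\sys(y)$ for the length of a shortest nonzero vector of a lattice $y$. By reduction theory, every $y\in X$ has a representative $g\in G$ with $\|g\|\ll\sys(y)^{-n}$. We fix one and call it \emph{reduced}.

The action of $G$ on $X$ is exponentially mixing \cite[Section 3]{KM}. There is $\kappa_0>0$ such that
\begin{equation}\label{eq:mixing}
\left|\int f_1(y)f_2(gy)\,dm_X(y)-\int f_1\,dm_X\int f_2\,dm_X\right|\ll\|g\|^{-\kappa_0}\|f_1\|_\Lip\|f_2\|_\Lip.
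\end{equation}
This form follows from the one with Sobolev norms by convolving with a bump function whose radius is a small negative power of $\|g\|$.

We also use quantitative non-divergence.

\begin{theorem}[{\cite[Theorem 4.3]{KLW}}]\label{t:KLW}
Let $h:\R\to\SL_p(\R)$ have polynomial entries of degree at most $k$, and let $0<\rho\le1$. Suppose that $\sup_{x\in K}\|h(x)v\|\ge\rho$ for all nonzero decomposable $v\in\bigwedge^i\Z^p$, $1\le i<p$. Then
\[
\mu\{x:\sys(h(x)\Z^p)<\eta\}\le C(\eta/\rho)^{c}\qquad(\eta>0),
\]
where $C,c>0$ depend only on $p$, $k$ and $K$.
\end{theorem}

The doubling and goodness hypotheses of \cite{KLW} follow from \eqref{eq:AR}. Indeed, the part of an interval $I$ where a polynomial of degree $k$ is smaller in modulus than $\eta$ times its maximum on $I$ consists of at most $k$ intervals of length $\mathrm O_k(\eta^{1/k}|I|)$.

\section{Effective recurrence and non-concentration}\label{s:walk}

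In this section we express $\Lambda_T(x)$ through a random walk. We then show that the walk avoids the cusp, and that its unipotent direction avoids proper subspaces.

\subsection{The random walk}

Identify $\R^d$ with the polynomials of degree at most $n$, and let $V(x)\in G$ be the shift $P\mapsto P(x+\cdot)$. Set
\begin{gather*}
c(T)=\diag(T^{n/d},T^{-1/d},\dots,T^{-1/d}),\\
a(r)=\diag(r^{1/2},r^{-1/2},1,\dots,1),\qquad u(x)=1+xE_{12}.
\end{gather*}
Then $\Lambda_T(x)=c(T)V(x)\Gamma$ and $a(r)u(x)=u(rx)a(r)$. For $|x|\le1$,
\begin{equation}\label{eq:linear}
c(T)V(x)c(T)^{-1}=u(Tx)+\mathrm O(Tx^2+|x|).
\end{equation}

From now on $T=b^M$, $N=\lfloor\theta M\rfloor$ and $R=b^N$. Note that $R^5\le T$ and $R^{2D}\le T^{1/d}$. Let $x$ have law $\mu$, and write $x=x_0+Rz/T$, where $x_0$ is formed by the first $M-N$ digits. Then $z$ has law $\mu$ and is independent of $x_0$. Let $z^{(j)}$ be the truncation of $z$ to $j$ digits, and define
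\[
y_0=a(R)^{-1}\Lambda_T(x_0),\qquad y_j=a(b^j)u(z^{(j)})y_0\quad(0\le j\le N).
\]
This is a random walk of the kind used in \cite{SW}, since
\begin{equation}\label{eq:step}
y_{j+\ell}=a(b^\ell)\,u\big(b^j(z^{(j+\ell)}-z^{(j)})\big)y_j.
\end{equation}
By \eqref{eq:linear},
\begin{equation}\label{eq:end}
\Lambda_T(x)=\big(1+\mathrm O(R^3/T)\big)a(R)u(z)y_0,
\end{equation}
and hence
\begin{equation}\label{eq:compare}
a(b^j/R)\Lambda_T(x)=\big(1+\mathrm O(1/R)\big)u\big(b^j(z-z^{(j)})\big)y_j,
\end{equation}
where $0\le b^j(z-z^{(j)})\le1$. Let $g_j$ be the reduced representative of $y_j$, and put
\[
\xi_j=g_j^{-1}E_{12}\,g_j\in\fg.
\]

\subsection{Effective recurrence}

The first lemma is a case of a result of Shah \cite{Shah}. We include a short proof.

\begin{lemma}\label{l:Shah}
Let $W$ be a finite-dimensional representation of $G$ with no nonzero fixed vector. Then $\sup_{x\in K}\|c(T)V(x)v\|\gg_WT^{1/d}\|v\|$ for all $v\in W$ and $T\ge1$.
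\end{lemma}

\begin{proof}
We have $c(T)=\exp((\log T)(E_{11}-1/d))$, and the eigenvalues of $E_{11}-1/d\in\fg$ on $W$ lie in $\frac1d\Z$. Let $W^-$ be the sum of its eigenspaces with nonpositive eigenvalue. By compactness, it is enough to show that $v=0$ if $V(x)v\in W^-$ for all $x\in K$.

Choose distinct $x_1,\dots,x_d\in K$, with Lagrange polynomials $L_1,\dots,L_d$, and let $p_i$ be the projection $P\mapsto P(x_i)L_i$. The matrix $V(x_i)p_iV(x_i)^{-1}$ is conjugate to $E_{11}$ by an element of the form $1+\sum_{j\ge2}t_jE_{j1}$, and such elements preserve $W^-$. So $v$ lies in the sum of the eigenspaces of $p_i-1/d$ with nonpositive eigenvalue. These $d$ elements of $\fg$ are diagonalizable, commute and add up to $0$. Hence each of them annihilates $v$. As the points vary, the projections $p_1$ span all matrices. Thus $\fg v=0$, and $v=0$.
\end{proof}

\begin{lemma}\label{l:rec}
There is $\kappa_1>0$ such that, for all $M$ and all $0\le j\le N$, each of the following events has probability $\mathrm O(\eta^{\kappa_1})$:
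\begin{enumerate}
\item[(i)] $\|g_j\|>1/\eta$, where $\eta>0$;
\item[(ii)] $|\tr(\xi_jZ)|\le\eta$ for some nonzero $Z\in\fg_\Z$ with $\|Z\|\le\eta^{-1/(4D)}$, where $1/R\le\eta\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the standard or the adjoint representation, acting on $\R^p$, where $\Z^p$ is identified with $\Z^d$ or $\fg_\Z$. Since $\pi$ is irreducible, a nonzero decomposable $v\in\bigwedge^i\Z^p$ with $1\le i<p$ is not fixed by $G$. The equivariant projection onto the complement of the fixed vectors is rational, so the projection of $v$ has norm $\gg1$. By Lemma~\ref{l:Shah}, Theorem~\ref{t:KLW} and the inequality $R^{2D}\le T^{1/d}$,
\begin{equation}\label{eq:nondiv}
\mu\big\{x:\sys\big(A\,\pi(c(T)V(x))\Z^p\big)<\eta\big\}\ll\eta^c,
\end{equation}
uniformly over $A\in\SL_p(\R)$ with $\|A^{-1}\|\ll R^2$. Taking $\pi$ standard and $A=a(b^j/R)$, we obtain (i) from \eqref{eq:compare}.

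For (ii), we may assume by (i) that $\|g_j\|\|g_j^{-1}\|\le\eta^{-1/(4D)}$. The matrix $\Ad(g_j)Z$ has $(2,1)$ entry $\tr(\xi_jZ)$, and $\Ad(u(\cdot))$ preserves this entry. On the event in (ii), \eqref{eq:compare} therefore shows that $\Ad(a(b^j/R)c(T)V(x))\fg_\Z$ contains some $Y\ne0$ with
\[
\|Y\|\ll\eta^{-1/(2D)},\qquad|Y_{21}|\ll\eta^{1-1/(2D)}.
\]
Let $A_\eta$ multiply the $(2,1)$ entry by $\eta^{1/D-1}$ and all other entries by $\eta^{1/D}$. It has determinant $1$ on $\fg$, and $\|A_\eta Y\|\ll\eta^{1/(2D)}$. Now apply \eqref{eq:nondiv} with $A=A_\eta\Ad(a(b^j/R))$.
\end{proof}

\subsection{Non-concentration near real subspaces}

Lemma~\ref{l:rec}(ii) concerns rational hyperplanes of small height. We now remove this restriction.

\begin{proposition}\label{p:nonconc}
There is $\kappa_2>0$ such that
\[
\mu\{\dist(\xi_j,L)\le\eta\}\ll\eta^{\kappa_2}
\]
for all $M$, all $0\le j\le N$, all $b^{-j}\le\eta\le1$ and all proper subspaces $L\subset\fg$.
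\end{proposition}

\begin{proof}
We use induction on $k=\dim L$. The case $k=0$ follows from Lemma~\ref{l:rec}(i). Suppose that the bound holds in dimension $k-1$ with exponent $\kappa'$, and fails in dimension $k<D$ for every exponent. Then there is a sequence of data $(M,j,\eta,L)$ with $\eta\to0$ along which the event
\[
\mathcal E=\{\dist(\xi_j,L)\le\eta,\ \|g_j\|\le\eta^{-o(1)}\}
\]
has probability $\eta^{o(1)}$. The second condition can be included by Lemma~\ref{l:rec}(i), if its $o(1)$ decays slowly enough. Call an event \emph{negligible} if its probability is $\mathrm O(\eta^c)$ for some $c>0$. Below, $C$ denotes constants depending only on $d$.

\medskip\noindent\textbf{Step 1}: \emph{integer matrices that almost preserve $L$.}
Fix $0<\sigma\le\sigma_0$, where $\sigma_0$ is small in terms of $d$ and $\kappa'$. Resample the last $\lfloor\sigma\log_b(1/\eta)\rfloor$ digits of $z^{(j)}$, obtaining $y_j',g_j',\xi_j'$. Then $y_j=u(S)y_j'$ with $|S|\le\eta^{-\sigma}$, and the event $|S|<\eta^{-\sigma/2}$ is negligible by \eqref{eq:AR}. By Cauchy--Schwarz, both samples lie in $\mathcal E$ with probability $\eta^{o(1)}$. We work on the event that they do and that $|S|\ge\eta^{-\sigma/2}$. There,
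\begin{equation}\label{eq:gamma}
\gamma:=g_j^{-1}u(S)g_j'\in\Gamma,\qquad\Ad(\gamma)\xi_j'=\xi_j,\qquad\eta^{-\sigma/3}\le\|\gamma\|\le\eta^{-2\sigma}.
\end{equation}

For $A\in\End(\fg)$, let $|A|_L$ be the norm of the induced map $L\to\fg/L$. This seminorm satisfies $|AA'|_L\le\|A\|\,|A'|_L+|A|_L\|A'\|$. Suppose that $|\Ad\gamma|_L>\eta^{1/2}$, and let $L_\gamma$ be the orthogonal complement in $L$ of a top singular vector of the induced map. Both $\xi_j'$ and $\Ad(\gamma)\xi_j'$ are within $\eta$ of $L$, so
\[
\dist(\xi_j',L_\gamma)\le\eta^{1/2-C\sigma}\le\eta^{1/4}.
\]
There are at most $\eta^{-C\sigma}$ possible matrices $\gamma$. By the induction hypothesis this case has probability $\mathrm O(\eta^{\kappa'/4-C\sigma})$, which is negligible. Hence, with probability $\eta^{o(1)}$, the matrix in \eqref{eq:gamma} belongs to
\[
\Sigma(\sigma)=\{\gamma\in\Gamma:\|\gamma\|\le\eta^{-2\sigma},\ |\Ad\gamma|_L\le\eta^{1/2}\}.
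\]
Applying this to several much smaller values of $\sigma$, we find elements of different norms, so $\#\Sigma(\sigma)\to\infty$. Finite subgroups of $\Gamma$ have bounded order. Thus $\Sigma(\sigma)$ eventually generates an infinite group.

\medskip\noindent\textbf{Step 2}: \emph{a rational invariant subspace.}
Let $\mathscr A(\sigma)\subset\End(\fg)$ be the unital real algebra generated by $\Ad\Sigma(\sigma)$. It has a basis consisting of products of at most $D^2$ generators. These products preserve $\fg_\Z$, have norm at most $\eta^{-C\sigma}$, and have seminorm at most $\eta^{1/2-C\sigma}$. If they spanned $\End(\fg)$, Cramer's rule would give $|A|_L\le\eta^{1/2-C\sigma}\|A\|$ for all $A$, which is false because $0<k<D$. So $\mathscr A(\sigma)$ is a proper subalgebra.

Let $\zeta>0$ be small in terms of $d$. The algebras $\mathscr A(\sigma_0\zeta^i)$ decrease with $i$. After passing to a subsequence, we can therefore fix $\sigma$ with $\mathscr A(\sigma)=\mathscr A(\zeta\sigma)=:\mathscr A$. Put
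\[
\mathfrak l=\{Z\in\fg:\ad Z\in\mathscr A\}.
\]
This subspace is invariant under $\Ad\Sigma(\sigma)$. It is proper, since $\ad\fg$ generates $\End(\fg)$ by Burnside's theorem. It is also nonzero. Indeed, the Zariski closure of the group generated by $\Sigma(\sigma)$ has positive dimension, and $\Ad$ maps it into $\mathscr A$, so its Lie algebra lies in $\mathfrak l$.

Apply Cramer's rule to the above basis of $\mathscr A(\zeta\sigma)$. It gives nonzero $Z,Z'\in\fg_\Z$ of norm at most $\eta^{-C\zeta\sigma}$ such that $Z\in\mathfrak l$ and $\tr(Z'Y)=0$ for all $Y\in\mathfrak l$.

\medskip\noindent\textbf{Step 3}: \emph{the contradiction.}
With probability $\eta^{o(1)}$, the matrix in \eqref{eq:gamma} lies in $\Sigma(\sigma)$, and then $\tr(Z'\Ad(\gamma)Z)=0$. Insert the identity
\[
\Ad(u(S))Y=Y+S[E_{12},Y]-S^2\tr(E_{12}Y)E_{12}
\]
with $Y=\Ad(g_j')Z$. If $\zeta$ is small enough, we get
\[
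|\tr(\xi_j'Z)\tr(\xi_jZ')|\le|S|^{-1}\eta^{-C\zeta\sigma}\le\eta^{\sigma/3}.
\]
One of the two factors is at most $\eta^{\sigma/6}$. For small $\zeta$, this event is negligible by Lemma~\ref{l:rec}(ii), applied with $\eta^{\sigma/6}$ in place of $\eta$. This is a contradiction.
\end{proof}

\section{Entropy of the random walk}\label{s:entropy}

Throughout this section $M\to\infty$ along a sequence, and $\cB=\cB_M$ is an event, depending only on the first $M$ digits of $x$, such that
\begin{equation}\label{eq:B}
\mu(\cB)\ge R^{-o(1)}\qquad\text{and}\qquad\max_{j\le N}\|g_j\|\le R^{o(1)}\ \text{ on }\cB.
\end{equation}
We show that the walk conditioned on $\cB$ acquires nearly full dimension.

All entropies are taken in base $b$ with respect to $\PP=\mu(\,\cdot\mid\cB)$. Fix a nonprincipal ultrafilter on the sequence. Let $\sH$ and $\sI$ be the limits along it of Shannon entropy and mutual information, divided by $N$. Our variables take $R^{\mathrm O(1)}$ values. So these limits are finite, obey the usual rules, and are not affected by events of probability $o(1)$.

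We say that $Y$ \emph{determines} $Y'$ if each value of $Y$ is compatible with at most $R^{o(1)}$ values of $Y'$. In that case $\sH(Y'\mid Y)=0$. For a random vector $Y$ and $s\ge0$, let $[Y]_s$ be the $b$-adic cube of side $b^{-\lfloor sN\rfloor}\asymp R^{-s}$ that contains it. For $0\le t\le1$, write $g(t)=g_{\lfloor tN\rfloor}$, $\xi(t)=\xi_{\lfloor tN\rfloor}$ and $\hat\xi(t)=\xi(t)/\|\xi(t)\|$. Define
\[
\sh(t,s)=\sH([g(t)]_s).
\]
This function is Lipschitz in $s$, and $0\le\sh(t,s)\le Ds$.

\begin{proposition}\label{p:entropy}
For every $\eps>0$ there is $s\in\{\frac12,\frac14,\frac18,\dots\}$ such that
\[
\sh(1-s/2,s)>(D-\eps)s.
\]
\end{proposition}

\subsection{Digits, lattice elements and flags}

By \eqref{eq:step}, for $0\le t<t+\tau\le1$ we can write
\begin{equation}\label{eq:cocycle}
g^+=a\,g\,\gamma,\qquad\text{where}\quad g^+=g(t+\tau),\quad g=u(z)g(t).
\end{equation}
Here $a=a(r)$ for a deterministic $r\asymp R^\tau$. In this section $z=z(t,t+\tau)\in[0,1]$ denotes the number formed by the digits read between the two times, and $\gamma=\gamma(t,t+\tau)\in\Gamma$. We have $\gamma(t,t'')=\gamma(t,t')\gamma(t',t'')$ for $t<t'<t''$.

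Up to a bounded factor, $\Ad(a)$ multiplies the $(i,j)$ entry by $R^{\tau\alpha_{ij}}$. The matrix $\alpha$ is antisymmetric, and its positive entries are $\alpha_{12}=1$ and $\alpha_{1j}=\alpha_{j2}=\frac12$ for $j\ge3$. Their sum is $n$.

Let $\cP$ be the string of all digits of $x$ read up to time $t$. Let $z_1,\dots,z_k$ be copies of $z$ that are conditionally independent given $\cP$. By \eqref{eq:B}, the entropy of the first $M$ digits is within $o(N)$ of its largest possible value. The chain rule gives
\begin{equation}\label{eq:digits}
\sH(z_1,\dots,z_k\mid\cP)=k\delta\tau,
\end{equation}
which is again maximal. In particular, each $z_i$ has zero $\sI$-information about $\cP$ and the other copies jointly.

We will use a standard consequence of the data processing inequality. If $A$ is a set of pairs and $\PP((Y,y')\in A)\le R^{-c+o(1)}$ uniformly over fixed $y'$, then
\begin{equation}\label{eq:KL}
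\lim\PP((Y,Y')\in A)\le\sI(Y;Y')/c.
\end{equation}
For instance, \eqref{eq:AR}, \eqref{eq:B} and \eqref{eq:KL} show that $|z_1-z_2|\ge R^{-o(1)}$ with probability $1-o(1)$.

For $h\in G$, let $F(h)$ be the pair formed by the line through the first row of $h$ and the line through the second column of $h^{-1}$. Such pairs form a compact manifold $\mathcal F$ of dimension
\[
m=2n-1,
\]
on which $G$ acts transitively on the right by $F(h)h'=F(hh')$. Split $\mathcal F$ into finitely many pieces, each relatively compact in a chart. We regard $F(h)$ as a vector in $\R^m$, and include the index of its piece in $[F(h)]_s$.

\begin{lemma}\label{l:determine}
In the notation of \eqref{eq:cocycle}, the following hold.
\begin{enumerate}
\item[(i)] For $s\ge0$, $[g^+]_{s+\tau}$ determines $[g]_s$.
\item[(ii)] $\gamma$ determines $[F(g)]_{\tau/2}$ and $[\hat\xi(t+\tau)]_{\tau/2}$.
\item[(iii)] $\sH([F(g)]_\tau\mid\gamma)\le(n-1)\tau$.
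\end{enumerate}
\end{lemma}

\begin{proof}
We compare two outcomes, marking the second with a tilde. If they have the same $[g^+]_{s+\tau}$, then $\tilde g^+=hg^+$ with $\|h-1\|\le R^{-s-\tau+o(1)}$. Hence
\[
\tilde g\,\tilde\gamma\gamma^{-1}=(a^{-1}ha)g=g+\mathrm O(R^{-s+o(1)}).
\]
The integer matrix $\tilde\gamma\gamma^{-1}$ thus has norm at most $R^{o(1)}$, and (i) follows.

If they have the same $\gamma$, put $h=\tilde gg^{-1}$ and $h^+=aha^{-1}=\tilde g^+(g^+)^{-1}$. These matrices and their inverses have norm at most $R^{o(1)}$. So the entries of $h^{\pm1}$ are at most $R^{-\tau\alpha_{ij}+o(1)}$, and those of $(h^+)^{\pm1}$ are at most $R^{\tau\alpha_{ij}+o(1)}$.

It follows that $F(h)$ is within $R^{-\tau/2+o(1)}$ of $F(1)$. Likewise, the line through $\Ad(h^+)^{-1}E_{12}$ is within $R^{-\tau/2+o(1)}$ of $\R E_{12}$. Since $F(\tilde g)=F(h)g$, this gives (ii). Moreover, each of the two lines in $F(h)$ has one affine coordinate at most $R^{-\tau+o(1)}$, and its other $n-1$ coordinates are at most $R^{-\tau/2+o(1)}$. So $F(h)$ lies in one of $R^{(n-1)\tau+o(1)}$ balls of radius $R^{-\tau}$, which gives (iii).
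\end{proof}

\subsection{Choice of a good time}

The next lemma says that any information which the walk retains about its last steps must appear as a gain of entropy. We write $\langle\cdot\rangle_J$ for the average over $s$ in an interval $J$.

\begin{lemma}\label{l:gain}
In the notation of \eqref{eq:cocycle}, for every bounded interval $J\subset[2\tau,\infty)$,
\[
\langle\sh(t+\tau,s)-\sh(t,s)\rangle_J\ge\sI([g]_\tau;z)-\mathrm O_d(\tau^2/|J|).
\]
Consequently, $\sh(t,s)$ is nondecreasing in $t$.
\end{lemma}

\begin{proof}
For $s\ge2\tau$, Lemma~\ref{l:determine}(i) gives
\[
\sh(t+\tau,s)=\sH([g^+]_s\mid z)+\sI([g^+]_s;z)\ge\sH([g^+]_s\mid z)+\sI([g]_\tau;z).
\]
We must therefore bound $\sH([g^+]_s\mid z)$ from below.

Let $\cC=[g(t)]_\tau$. In each cube that occurs, fix a value $g_*$ of $g(t)$, and put $Y=g(t)g_*^{-1}-1$. Then $\|Y\|\le R^{-\tau+o(1)}$, and
\[
g^+=\big(1+\Ad(au(z))Y\big)g_*^+,\qquad g_*^+=au(z)g_*\gamma.
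\]
The matrix $g_*^+$ has norm at most $R^{o(1)}$ and lies in the coset $au(z)g_*\Gamma$, so $(\cC,z)$ determines it. Also, $([g^+]_s,z)$ determines $\cC$ by Lemma~\ref{l:determine}(i). Hence
\begin{equation}\label{eq:Y}
\sH([g^+]_s\mid z)=\sH\big(\cC,[\Ad(au(z))Y]_s\bigm|z\big).
\end{equation}

Take two copies $z_1,z_2$ as in \eqref{eq:digits}. We may assume that $|z_1-z_2|\ge R^{-o(1)}$. Let $q$ be the identity matrix with its upper left block replaced by $\left(\begin{smallmatrix}1&z_1\\1&z_2\end{smallmatrix}\right)$, and let $W=\Ad(q)Y$. For a matrix $\mathbf s=(s_{ij})$ of scales, put
\[
\Phi(\mathbf s)=\sH\big(\cC,([W_{ij}]_{s_{ij}})_{i,j}\bigm|z_1,z_2\big).
\]
In the argument of $\Phi$, a number stands for the matrix with all entries equal to it. By \eqref{eq:digits}, $\Phi(s)=\sh(t,s)$ for $s\ge\tau$.

The matrix $qu(-z_1)$ is lower triangular, so $aqu(-z_1)a^{-1}$ and its inverse have norm at most $R^{o(1)}$. Given $z_1,z_2$, the cubes $[\Ad(au(z_1))Y]_s$ and $[\Ad(a)W]_s$ thus determine each other. Exchanging the first two rows of $q$, we see the same for $[\Ad(au(z_2))Y]_s$ and $[\Ad(a^{-1})W]_s$. So \eqref{eq:Y} yields
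\begin{equation}\label{eq:Phi}
2\,\sH([g^+]_s\mid z)\ge\Phi(s+\tau\alpha)+\Phi(s-\tau\alpha).
\end{equation}

For a matrix $\chi$ of zeros and ones, let $\Delta_\chi(s)=\Phi(s+\frac\tau2\chi)-\Phi(s)$. Then $0\le\Delta_\chi\le d^2\tau$, and $\Delta_\chi+\Delta_{1-\chi}\ge\Delta_1$ by subadditivity of conditional entropy. For $k=-1,0,1,2$, let $\chi_k$ indicate the entries with $2\alpha_{ij}\ge k$. We pass from $s-\tau$ to $s+\tau\alpha$ by adding the matrices $\frac\tau2\chi_k$ in this order. Just before $\frac\tau2\chi_k$ is added, all scales are at most $s+(k-1)\tau/2$, with equality on the support of $\chi_k$. Since conditioning lowers entropy,
\[
\Phi(s+\tau\alpha)\ge\sh(t,s-\tau)+\sum_{k=-1}^2\Delta_{\chi_k}\big(s+(k-1)\tau/2\big).
\]
The same holds for $\Phi(s-\tau\alpha)$ with $1-\chi_{1-k}$ in place of $\chi_k$. Shifting $s$ by $\mathrm O(\tau)$ changes $\langle\Delta_\chi\rangle_J$ by $\mathrm O(\tau^2/|J|)$. The average of the right side of \eqref{eq:Phi} is therefore at least
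\[
2\langle\sh(t,s-\tau)\rangle_J+4\langle\Delta_1\rangle_J-\mathrm O(\tau^2/|J|)=2\langle\sh(t,s)\rangle_J-\mathrm O(\tau^2/|J|).
\]
This proves the inequality. For the last assertion, split a time interval into steps of length $\tau\to0$, add the inequalities, and then shrink $J$ to a point.
\end{proof}

In what follows, $o(\tau)$ refers to the limit $\tau\to0$ through powers of $\frac12$, taken after the limit in $M$.

\begin{lemma}\label{l:goodtime}
For each $\tau\in\{\frac18,\frac1{16},\dots\}$ one can choose $t$ with $[t-\tau,t+\tau]\subset[\frac12,\frac34]$ so that, in the notation of \eqref{eq:cocycle},
\[
\iota:=\sI([g]_\tau;z)+\sI\big(\gamma(t-\tau,t);\gamma(t,t+\tau)\big)=o(\tau).
\]
\end{lemma}

\begin{proof}
There are $1/(8\tau)$ odd multiples $t$ of $\tau$ in $[\frac12,\frac34]$. It suffices to show that the sum of $\iota$ over them tends to $0$.

Apply Lemma~\ref{l:gain} with $J=[2\sqrt\tau,3\sqrt\tau]$ to all multiples of $\tau$ in $[\frac12,\frac34)$. The left sides telescope, so the first terms of $\iota$ add up to $\mathrm O(\sqrt\tau)$.

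Next, let $e(\tau)$ be the sum of $\sH(\gamma(t,t+\tau))$ over the same multiples. It is bounded, because $\|\gamma(t,t+\tau)\|\le R^{\tau/2+o(1)}$. Two consecutive elements $\gamma$ determine their product, so the second terms of $\iota$ add up to at most $e(\tau)-e(2\tau)$. In particular, $e(\tau)$ is monotone. It therefore converges, and $e(\tau)-e(2\tau)\to0$.
\end{proof}

\subsection{Entropy at a good time}

Let $t$ be given by Lemma~\ref{l:goodtime}, and keep the notation of \eqref{eq:cocycle}. For $h\in G$ with first rows $h_1,h_2$, put
\[
\vartheta(h)=\frac{h_1\cdot h_2}{\|h_2\|^2},\qquad\bar h=u(-\vartheta(h))h.
\]
Left multiplication by $u(x)$ adds $x$ to $\vartheta(h)$ and fixes $\bar h$. On matrices of norm at most $R^{o(1)}$, the map $h\mapsto(\vartheta(h),\bar h)$ is bi-Lipschitz with constant $R^{o(1)}$.

\begin{lemma}\label{l:U}
Uniformly for $0<s\le\tau/2$, we have $\sH([g]_s\mid[\bar g]_s)\ge s-o(\tau)$.
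\end{lemma}

\begin{proof}
We use an argument of Kaimanovich and Vershik \cite{KV}. Fix $\eps>0$ and take $r$ from Lemma~\ref{l:sums}. Let $z_1,\dots,z_r$ be as in \eqref{eq:digits}, and put $S_k=\vartheta(g(t))+z_1+\dots+z_k$. Note that $\bar g$ is a function of $\cP$. A prime will indicate conditioning on $[\bar g]_s$, so the quantity to be estimated is $\sH'([S_1]_s)$. For $2\le k\le r$,
\begin{align*}
\sH'([S_k]_s)-\sH'([S_{k-1}]_s)&\le\sI'([S_k]_s;z_k)\\
&\le\sI'\big([\vartheta(g(t))+z_k]_s,z_1,\dots,z_{k-1};\,z_k\big)\\
&=\sI'\big([\vartheta(g(t))+z_k]_s;\,z_k\big)\le\sI([g]_s;z)\le\iota,
\end{align*}
where the equality uses \eqref{eq:digits}.

Given $\cP$, Lemma~\ref{l:sums} shows that each value of $[S_r]_s$ comes from $\mathrm O(R^{r\delta\tau-(1-\eps)s})$ tuples $(z_1,\dots,z_r)$. By \eqref{eq:digits}, $\sH'([S_r]_s)\ge\sH([S_r]_s\mid\cP)\ge(1-\eps)s$. Hence $\sH'([S_1]_s)\ge(1-\eps)s-r\iota$. As $\eps$ is arbitrary, the lemma follows.
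\end{proof}

\begin{lemma}\label{l:flag}
We have $\sH([F(g)]_{\tau/2})\ge m\tau/2-o(\tau)$.
\end{lemma}

\begin{proof}
Write $F=F(g)$. By the chain rule, it is enough to prove, for each fixed $l\ge1$ and $s=2^{-l}\tau$, that
\begin{equation}\label{eq:window}
\sH([F]_s\mid[F]_{s/2})\ge ms/2-o(\tau).
\end{equation}

\medskip\noindent\textbf{Step 1}: \emph{one direction.}
For $Z\in\fg$ and $p\in\mathcal F$, let $Z(p)\in\R^m$ be the velocity of $x\mapsto p\exp(xZ)$ at $0$. The linear maps $Z\mapsto Z(p)$ are surjective, uniformly in $p$. Put $\xi=\xi(t)$, so that $u(x)g=g\exp(x\xi)$. Looking at the first row of $u(x)g$, we see that $\|\xi(F)\|\ge R^{-o(1)}$.

Let $\Xi=[\hat\xi(t)]_s$. Fix an attained value in each cube, and let $Z$, $p$ and $F^\circ$ be the values fixed in $\Xi$, $[F]_{s/2}$ and $[F]_s$ respectively. Put $v=Z(p)$, so that $\|v\|\ge R^{-o(1)}$. Let $\pi_v$ be the orthogonal projection with kernel $\R v$.

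Suppose that two outcomes $g,\tilde g$ give the same value of $\mathcal Q=([\bar g]_s,[g]_{s/2})$. Then $\tilde g=u(x)g+\mathrm O(R^{-s+o(1)})$ for some $|x|\le R^{-s/2+o(1)}$. Hence $\tilde\xi=\xi+\mathrm O(R^{-s+o(1)})$, and Taylor's formula gives
\[
F(\tilde g)=F(g)+x\|\xi\|v+\mathrm O(R^{-s+o(1)})
\]
when the two flags lie in the same piece. So $\mathcal Q$ determines $\Xi$, $[F]_{s/2}$ and $[\pi_vF^\circ]_s$, while $(\mathcal Q,[F]_s)$ determines $[g]_s$. Also, $\sH([g]_{s/2}\mid[\bar g]_s)\le s/2$. By Lemma~\ref{l:U},
\begin{equation}\label{eq:onedir}
\sH\big(F^\circ\bigm|[F]_{s/2},\Xi,[\pi_vF^\circ]_s\big)\ge\sH([g]_s\mid\mathcal Q)\ge s/2-o(\tau).
\end{equation}

\medskip\noindent\textbf{Step 2}: \emph{many directions.}
By Lemma~\ref{l:determine}(ii), $\gamma(t-\tau,t)$ determines $\Xi$, and $\gamma(t,t+\tau)$ determines $F^\circ$. Thus $\sI(\Xi;F^\circ)\le\iota$. Let $\Xi_1,\dots,\Xi_m$ be copies of $\Xi$ that are conditionally independent given $F^\circ$, with associated $Z_i$ and $v_i=Z_i(p)$. Then
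\begin{equation}\label{eq:copies}
\sI\big(\Xi_i;\,F^\circ,(\Xi_j)_{j\ne i}\big)\le\iota.
\end{equation}
Put $\mathcal V=([F]_{s/2},\Xi_1,\dots,\Xi_m)$. By \eqref{eq:copies}, conditioning on one further copy lowers the left side of \eqref{eq:onedir} by at most $\iota$. So
\begin{equation}\label{eq:alldir}
\sH\big(F^\circ\bigm|\mathcal V,[\pi_{v_i}F^\circ]_s\big)\ge s/2-o(\tau)\qquad(1\le i\le m).
\end{equation}

Fix $0<\eps<1$. If $v_i$ is within $R^{-\eps s}$ of the span of $v_1,\dots,v_{i-1}$, then $Z_i$ is within $\mathrm O(R^{-\eps s})$ of a proper subspace of $\fg$ that depends only on $F^\circ$ and the earlier copies. For a fixed subspace, this has probability at most $R^{-\kappa_2\eps s+o(1)}$, by Proposition~\ref{p:nonconc} and \eqref{eq:B}. By \eqref{eq:KL} and \eqref{eq:copies},
\begin{equation}\label{eq:general}
\lim\PP\big(|\det(v_1,\dots,v_m)|<R^{-m\eps s}\big)\le\frac{m\iota}{\kappa_2\eps s}.
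\end{equation}

\medskip\noindent\textbf{Step 3}: \emph{adding the entropies.}
Fix a value of $\mathcal V$ outside the event in \eqref{eq:general}. Write $F^\circ=\sum f_iv_i$, and put $U_i=[f_i]_s$. The change of basis and its inverse have norm at most $R^{\mathrm O(\eps s)}$. So $F^\circ$ and $(U_1,\dots,U_m)$ fix each other up to $R^{\mathrm O(\eps s)}$ choices, and $[\pi_{v_i}F^\circ]_s$ fixes $(U_j)_{j\ne i}$ up to $R^{\mathrm O(\eps s)}$ choices. By the chain rule, the entropy of $(U_1,\dots,U_m)$ is at least the sum over $i$ of its conditional entropies given $(U_j)_{j\ne i}$.

Average this over $\mathcal V$. On the event in \eqref{eq:general}, use the trivial bound $\mathrm O(sN)$ for the entropy of $F^\circ$. We obtain
\[
\sH(F^\circ\mid\mathcal V)\ge\sum_{i=1}^m\sH\big(F^\circ\bigm|\mathcal V,[\pi_{v_i}F^\circ]_s\big)-\mathrm O(\eps s+\iota/\eps),
\]
with an implied constant depending only on $n$ and $K$. Insert \eqref{eq:alldir}, let $\tau\to0$, and then let $\eps\to0$. This gives \eqref{eq:window}.
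\end{proof}

\subsection{Proof of Proposition~\ref{p:entropy}}

Suppose that the proposition fails for some $\eps>0$. By the monotonicity in Lemma~\ref{l:gain},
\begin{equation}\label{eq:deficit}
\sh(t,s)\le(D-\eps)s\qquad\text{for all }t\le\tfrac34\text{ and }s\in\{\tfrac12,\tfrac14,\dots\}.
\end{equation}
We show that this forces a loss in the entropy of the elements $\gamma$.

Fix a power of two $C_0>(4D+4)/\kappa_0$. Let $s$ be a small power of $\frac12$, put $\ell=C_0s$, and consider \eqref{eq:cocycle} on an interval $[t,t+\ell]\subset[0,\frac34]$. Prescribe $z$, $[g(t)]_s$ and $[g^+]_s$. Then $g\in B_\rho h_1$ and $g^+\in B_\rho h_2$, where $\rho=R^{-s+o(1)}$ and $h_1,h_2$ are fixed matrices of norm at most $R^{o(1)}$. The sets $B_{4\rho}h_i$ inject into $X$.

For each possible value of $\gamma$, the set
\[
\{h\in B_{3\rho}h_1:ah\gamma\in B_{3\rho}h_2\}
\]
contains a translate of $B_\rho\cap a^{-1}B_\rho a$, so its Haar measure is $\gg\rho^DR^{-n\ell}$. These sets are disjoint. Apply \eqref{eq:mixing} to bump functions equal to $1$ on $B_{3\rho}h_i\Gamma$ and supported on $B_{4\rho}h_i\Gamma$. It bounds the total measure of the sets by
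\[
\mathrm O(\rho^{2D}+\rho^{-2}R^{-\kappa_0\ell/2})=\mathrm O(\rho^{2D}).
\]
So $\gamma$ has at most $R^{n\ell-Ds+o(1)}$ possible values. With \eqref{eq:deficit}, this gives
\[
\sH\big(\gamma,[g(t+\ell)]_s\bigm|z,[g(t)]_s\big)\le n\ell-\eps s=(n-\eps')\ell,\qquad\eps'=\eps/C_0.
\]

Now take $t$ and $\tau$ as in Lemma~\ref{l:goodtime}, with $z=z(t,t+\tau)$ and $g=u(z)g(t)$. Split $[t,t+\tau/2]$ into intervals of length $\ell$, and use the chain rule. The initial cube $[g(t)]_s$ contributes at most $Ds$. Letting $s\to0$, we find
\[
\sH\big(\gamma(t,t+\tau/2)\bigm|z\big)\le(n-\eps')\tau/2.
\]
The matrix $g$ is within $R^{-\tau/2+o(1)}$ of $u(z(t,t+\tau/2))g(t)$. Lemma~\ref{l:determine}(iii) on $[t,t+\tau/2]$ therefore yields
\begin{align*}
\sH([F(g)]_{\tau/2})&\le\sI([g]_\tau;z)+\sH\big(\gamma(t,t+\tau/2)\bigm|z\big)+(n-1)\tau/2\\
&\le(m-\eps')\tau/2+o(\tau).
\end{align*}
This contradicts Lemma~\ref{l:flag}.\qed

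\section{Effective equidistribution on branches}\label{s:equi}

\begin{proof}[Proof of Theorem~\ref{t:equi}]
We may assume that $\int f\,dm_X=0$ and $\|f\|_\Lip\le1$. For $\ell\ge0$, put
\[
f_\ell(y)=\int f(a(b^\ell)u(z)y)\,d\mu(z).
\]
Then $\|f_\ell\|_\Lip\ll b^\ell$. By \eqref{eq:mixing} and \eqref{eq:AR}, there is $0<\eps<\frac12$ such that
\begin{equation}\label{eq:L2}
\int f_\ell^2\,dm_X\ll\iint(1+b^\ell|z-z'|)^{-\kappa_0}\,d\mu(z)\,d\mu(z')\ll b^{-4\eps\ell}.
\end{equation}

By \eqref{eq:end}, the sum in the theorem equals $\mathbb E|f_N(y_0)|+\mathrm O(1/R)$, where $\mathbb E$ is expectation under $\mu$. If the theorem is false, there is thus a sequence $M\to\infty$, with functions $f=f^{(M)}$, along which $\mathbb E|f_N(y_0)|\ge R^{-o(1)}$.

Define $\ell_i$ by $N-\ell_i=\lfloor(1-2^{-i})N\rfloor$, and put $Y_i=f_{\ell_i}(y_{N-\ell_i})$. This is the conditional expectation of $f(a(R)u(z)y_0)$ given the first $M-\ell_i$ digits of $x$. So $(Y_i)$ is a martingale bounded by $1$, with $Y_0=f_N(y_0)$. Let $\cB^{(k)}$ be the event that $|Y_i|>b^{-\eps\ell_i}$ for all $1\le i\le k$. Stopping at the first $i$ where this fails, we get
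\[
\mathbb E|Y_0|\le\mu(\cB^{(k)})+b^{-\eps\ell_k}.
\]
Hence $\mu(\cB^{(k)})\ge R^{-o(1)}$ for each fixed $k$, and also when $k\to\infty$ slowly enough with $M$. By Lemma~\ref{l:rec}(i) and a union bound over $j\le N$, this last event has a subset $\cB$ satisfying \eqref{eq:B}.

Fix $i\ge2$, and put $s=2^{1-i}$ and $\ell=\ell_i$, so that $b^{2\ell}\asymp R^s$. Choose a maximal $R^{-s}$-separated set of values $h$ taken by $g(1-s/2)$ on $\cB$. For a suitable $\rho=R^{-s-o(1)}$, the sets $B_\rho h$ are disjoint. They project to $X$ with total multiplicity at most $R^{o(1)}$, and their images lie in $\{|f_\ell|>b^{-\eps\ell}/2\}$. By \eqref{eq:L2}, that set has measure $\mathrm O(R^{-\eps s})$. There are therefore at most $R^{(D-\eps)s+o(1)}$ points $h$, and
\[
\sh(1-s/2,s)\le(D-\eps)s.
\]
This holds for all $i\ge2$, contrary to Proposition~\ref{p:entropy}.
\end{proof}

\section{Proof of Theorems~\ref{t:main} and~\ref{t:sim}}\label{s:proof}

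We treat the two theorems together, as the \emph{polynomial case} and the \emph{simultaneous case}. Define $k$ and $\beta>0$ by
\[
k=1,\quad1+\beta=\frac{w+1}{d}\qquad\text{or}\qquad k=n,\quad1+\beta=\frac{n(\lambda+1)}{d},
\]
respectively. Choose $\eps_0$ so small that
\begin{equation}\label{eq:beta}
\beta<\min\Big\{\frac{\kappa}{n+1},\frac{\delta}{2n}\Big\}
\end{equation}
throughout the range. Put $\eta=T^{-\beta}$, where $T=b^M$ as before. In both cases, the number $s$ in the statement satisfies
\begin{equation}\label{eq:s}
s=\delta-\frac{k\beta}{1+\beta},\qquad(\eta/T)^{\delta-s}=\eta^k.
\end{equation}
In the simultaneous case we use the lattice dual to $\Lambda_T(x)$. It equals $c(T)^{-1}V(-x)^{\mathsf T}\Z^d$, and $V(-x)^{\mathsf T}$ maps $(1,x,\dots,x^n)$ to $(1,0,\dots,0)$.

\subsection{The upper bound}

\begin{proposition}\label{p:upper}
The set $\{x\in K:w_n(x)>w\}$, respectively $\{x\in K:\lambda_n(x)>\lambda\}$, has Hausdorff dimension at most $s$.
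\end{proposition}

\begin{proof}
In the polynomial case, let $E_M$ be the set of $x\in K$ for which some nonzero integer polynomial of degree at most $n$ has $H(P)\le T^{1/d}$ and $|P(x)|\le T^{-w/d}=\eta T^{-n/d}$. In the simultaneous case, let $E_M$ be the set of $x\in K$ for which some $1\le q\le T^{n/d}$ has $\max_i\dist(qx^i,\Z)\le T^{-\lambda n/d}=\eta T^{-1/d}$. The set in the statement is contained in $\limsup E_M$.

If $x$ is within $\eta/T$ of $E_M$, the same inequalities hold up to a constant factor. Then $\Lambda_T(x)$, respectively its dual, has a nonzero vector in the box
\[
C\big([-\eta,\eta]\times[-1,1]^n\big),\qquad\text{respectively}\qquad C\big([-1,1]\times[-\eta,\eta]^n\big),
\]
for a suitable constant $C$. Let $\phi:\R^d\to[0,1]$ be $\mathrm O(1/\eta)$-Lipschitz, equal to $1$ on this box, and supported on its double. Let $f(y)$ be the maximum of $\phi$ over the nonzero vectors of $y$, respectively of its dual. Then $\|f\|_\Lip\ll1/\eta$, and $\int f\,dm_X\ll\eta^k$ by Siegel's mean value theorem.

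By Theorem~\ref{t:equi} and \eqref{eq:beta}, the $\eta/T$-neighborhood of $E_M$ has $\mu$-measure $\mathrm O(\eta^k+T^{-\kappa}/\eta)=\mathrm O(\eta^k)$. By \eqref{eq:AR} and \eqref{eq:s}, $E_M$ is covered by $\mathrm O((\eta/T)^{-s})$ intervals of length $\eta/T$. Summing over $M$ gives $\cH^{s'}(\limsup E_M)=0$ for every $s'>s$.
\end{proof}

\subsection{The lower bound}

Fix a small $r_0>0$ such that $B_{4r_0}$ injects into $X$. Define $f:X\to[0,1]$ by
\[
f(g\Gamma)=\Big(1-\frac{\|g-1\|}{r_0}\Big)\prod_{j=2}^{k+1}\max\Big\{0,1-\frac{|g_{1j}|}{\eta}\Big\}\qquad(g\in B_{r_0}),
\]
and $f=0$ elsewhere. Then $\|f\|_\Lip\ll1/\eta$ and $\int f\,dm_X\asymp\eta^k$. Consider the open sets
\[
A_M=\{x\in\R:f(\Lambda_T(x))>0\}.
\]

\begin{lemma}\label{l:AM}
\begin{enumerate}
\item[(i)] A transcendental $x\in\limsup A_M$ has $w_n^*(x)\ge w$, respectively $\lambda_n(x)\ge\lambda$.
\item[(ii)] For large $M$, every interval $I$ with $|I|\le1/T$ satisfies $\mu(A_M\cap I)\ll(\eta/T)^\delta$.
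\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in A_M$, and write $\Lambda_T(x)=g\Gamma$ with $g\in B_{r_0}$. In the polynomial case, the second column of $g$ comes from an integer polynomial $P$ with
\[
H(P)\ll T^{1/d},\qquad|P'(x)|\asymp T^{1/d},\qquad|P(x)|<\eta T^{-n/d}.
\]
For large $M$, it has a real root $\alpha$ with $|x-\alpha|\ll\eta/T=T^{-(w+1)/d}$. Gelfond's inequality gives $H(\alpha)\ll T^{1/d}$. In the simultaneous case, the first row of $g^{-1}$ is a vector of the dual lattice, and it equals $(1/g_{11},0,\dots,0)+\mathrm O(\eta)$. It yields an integer $q\asymp T^{n/d}$ with $\max_i\dist(qx^i,\Z)\ll\eta T^{-1/d}\ll q^{-\lambda}$. This proves (i).

Now let $x'\in A_M$ with $|x'-x|\le r_0/T$, and write $\Lambda_T(x')=g'\Gamma$ with $g'\in B_{r_0}$. By \eqref{eq:linear} and the choice of $r_0$, we have $g'=c(T)V(x'-x)c(T)^{-1}g$. Hence
\[
g'_{12}=g_{12}+T(x'-x)g_{22}+\mathrm O(|x'-x|).
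\]
Since $|g_{12}|,|g'_{12}|<\eta$ and $g_{22}\asymp1$, we get $|x'-x|\ll\eta/T$. Now (ii) follows from \eqref{eq:AR}.
\end{proof}

The next proof adapts the content estimate in \cite[Section 5]{HL}.

\begin{proposition}\label{p:content}
Let $B$ be a ball of radius at most $1$ centered on $K$. For all sufficiently large $M$,
\[
\cH^s_\infty(K\cap A_M\cap B)\gg\mu(B),
\]
with an implied constant independent of $B$ and $M$.
\end{proposition}

\begin{proof}
Call $\omega\in\cD^{M-N}$ \emph{good} if $\int f(\Lambda_T(x))\,d\mu_\omega(x)$ is within a factor $2$ of $\int f\,dm_X$. By Theorem~\ref{t:equi}, the other branches have total measure $\mathrm O(T^{-\kappa}\eta^{-k-1})$, which tends to $0$ by \eqref{eq:beta}. Let $U$ be the union of the good branches contained in $B$. For large $M$ we have $\mu(U)\gg\mu(B)$. The measure
\[
d\nu(x)=\eta^{-k}\,\mathbf 1_U(x)\,f(\Lambda_T(x))\,d\mu(x)
\]
is carried by $K\cap A_M\cap B$ and has total mass $\gg\mu(B)$. It remains to show that $\nu(I)\ll|I|^s$ for every interval $I$. We may assume $|I|\le1$.

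\medskip\noindent\textbf{Case I}: $|I|\ge R/T$.
Each $\omega\in\cD^{M-N}$ satisfies $\nu(K_\omega)\ll\mu(K_\omega)$, and $K_\omega$ has diameter at most $R/T$. Hence $\nu(I)\ll\mu(3I)\ll|I|^\delta\le|I|^s$.

\medskip\noindent\textbf{Case II}: $1/T\le|I|<R/T$.
Cover $K\cap I$ by $\mathrm O((T|I|)^\delta)$ intervals of length $1/T$. By Lemma~\ref{l:AM}(ii),
\[
\nu(I)\ll\eta^{\delta-k}|I|^\delta\le T^{\beta(k-\delta)-(1-\theta)(\delta-s)}|I|^s.
\]
By \eqref{eq:s}, the exponent of $T$ is nonpositive when $(1-\theta)/(1+\beta)\ge1-\delta/k$. This holds because $\theta+\beta\le\delta/n$.

\medskip\noindent\textbf{Case III}: $|I|<1/T$.
By Lemma~\ref{l:AM}(ii), \eqref{eq:AR} and \eqref{eq:s},
\[
\nu(I)\ll\eta^{-k}\min\{|I|,\eta/T\}^\delta\le\eta^{-k}(\eta/T)^{\delta-s}|I|^s=|I|^s.\qedhere
\]
\end{proof}

\begin{proof}[Completion of the proof of Theorems~\ref{t:main} and~\ref{t:sim}]
Consider the polynomial case, and write $s=s(w)$. This function is continuous and strictly decreasing. Algebraic numbers form a countable set and can be ignored. Proposition~\ref{p:content}, Theorem~\ref{t:MTP} and Lemma~\ref{l:AM}(i) give
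\[
\cH^{s(w)}(\{x\in K:w_n^*(x)\ge w\})=\infty.
\]
Applying Proposition~\ref{p:upper} to exponents increasing to $w$, we obtain
\[
\hdim\{x\in K:w_n(x)\ge w\}\le s(w).
\]
Applying it to exponents decreasing to $w$, we see that $\{x\in K:w_n(x)>w\}$ is a countable union of sets of dimension less than $s(w)$. That set is therefore $\cH^{s(w)}$-null. Since $w_n^*\le w_n$, all the assertions of Theorem~\ref{t:main} follow. The same argument, with $\lambda_n$ in place of both $w_n$ and $w_n^*$, proves Theorem~\ref{t:sim}.
\end{proof}

\end{document}
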